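\documentclass[11pt,leqno]{amsart}
\usepackage[letterpaper,margin=1.15in]{geometry}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathscr C}
\newcommand{\cD}{\mathscr D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

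\title{Strongly $F$-regular boundaries of bounded index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a strongly $F$-regular local ring of dimension $d$ and $F$-signature $s$. For every integer $N\geq C_ds^{-(3d+5)}$ we construct a boundary $\Delta$ such that $N(K_R+\Delta)\sim0$ and $(R,\Delta)$ is strongly $F$-regular. The constant $C_d$ does not depend on the characteristic. This bounds complements in positive characteristic, in every dimension, in terms of the $F$-signature. We deduce that a projective variety over a number field is of Fano type unless the $F$-signatures of its reductions decay like a power of $p$. We also determine when a question of Polstra and Tucker has a positive answer: boundaries approximate the $F$-signature of $R$ if and only if $R$ is $\Q$-Gorenstein.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

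Strong $F$-regularity is defined without any Cartier condition on the canonical divisor, while birational geometry works with pairs $(X,\Delta)$ for which $K_X+\Delta$ is $\Q$-Cartier. Schwede and Smith linked the two. They showed that a strongly $F$-regular ring has a strongly $F$-regular boundary, and that a globally $F$-regular variety is log Fano \cite{SS10}. Ajit recently proved that a single boundary even computes the test ideal of any normal $F$-finite ring \cite[Corollary~1.3]{Aj26}.

These boundaries come from $p^{-e}$-linear maps. Their index is only known to divide $p^e-1$, for an uncontrolled $e$. So, as \cite[Section~1.1]{Aj26} points out, they cannot be compared as $p$ varies. This is the obstacle to the main open problem in the subject: is a variety whose reductions are $F$-regular of Fano type? See \cite[Problem~5.3.1]{HW02} and \cite[Question~7.1]{SS10}.

In characteristic $0$ the index is controlled by Shokurov's theory of complements \cite{Sh00}. Birkar bounded log canonical complements \cite{Bi19}, and klt complements of $\epsilon$-lc Fano contractions are bounded in \cite{OAI26}. The proofs use the minimal model program and vanishing theorems. In characteristic $p$ those methods are available in low dimension, see \cite{Ji26} for threefolds. Our main result holds in every dimension and every characteristic.

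\begin{theorem}\label{thm:main}
For every $d\geq1$ there is a constant $C_d$ with the following property. Let $R$ be an $F$-finite strongly $F$-regular local ring of dimension $d$, and let $s=s(R)$ be its $F$-signature. For every integer
\[
 N\geq C_d\,s^{-(3d+5)}
\]
there is an effective $\Q$-divisor $\Delta$ such that $N(K_R+\Delta)\sim0$ and $(R,\Delta)$ is strongly $F$-regular. Moreover, $s(R,\Delta)$ is bounded below by a positive number depending only on $d$, $s$ and $N$.
\end{theorem}

The index has to depend on $s$. The cone over a rational normal curve of degree $n$ has $s=1/n$ and an exceptional divisor of log discrepancy $2/n$, so a klt boundary has index at least $n/2$. We actually prove more than Theorem~\ref{thm:main}: a bounded number of boundaries of index dividing $N$ serves for all ideals and exponents at once (Theorem~\ref{thm:family}). For cones we get an effective form of the theorem of Schwede and Smith.

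\begin{corollary}\label{cor:projective}
Let $X$ be a globally $F$-regular projective variety of dimension $d\geq1$ over an $F$-finite field, $L$ an ample Cartier divisor, and $s$ the $F$-signature of $\bigoplus_mH^0(X,mL)$ at the vertex. For every integer $N\geq C_{d+1}s^{-(3d+8)}$ there is an effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is globally $F$-regular and $-N(K_X+\Delta)\sim aL$ for an integer $a>0$.
\end{corollary}

The bound is polynomial in $1/s$, and this lets us lift boundaries to characteristic $0$. Ajit--Apsley \cite{AA26} and Luo--Polstra \cite{LP26} proved that the reductions of a klt type singularity have $F$-signature bounded away from $0$. Conversely, if the singularity is not of klt type, these $F$-signatures tend to $0$ \cite[Theorem~1.2]{AA26}. No rate is given there. We show that for projective varieties over number fields the decay is polynomial at most primes.

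\begin{theorem}\label{thm:reduction}
Let $X$ be a normal, geometrically integral projective variety of dimension $d\geq1$ over a number field. Let $L$ be an ample Cartier divisor whose section ring $S$ is generated in degree $1$. Write $S_\fp$ for its reduction modulo a prime $\fp$, and put
\[
 c=\frac1{2(d+2)(3d+8)}.
\]
If $X$ is not of Fano type, then there are only $O(\sqrt B)$ rational primes $p\leq B$ for which some $\fp\mid p$ has $s(S_\fp)\geq p^{-c}$.
\end{theorem}

So $X$ is of Fano type as soon as $s(S_\fp)\geq p^{-c}$ on a set of primes of positive upper density. This does not settle \cite[Question~7.1]{SS10}, which assumes only $s(S_\fp)>0$. That question remains open.

Finally we ask how much of $s(R)$ a boundary can keep. Polstra and Tucker asked whether $s(R)$ is the supremum of the numbers $s(R,\Delta)$ with $K_R+\Delta$ $\Q$-Cartier of index prime to $p$ \cite[Question~7.5]{PT18}. Ajit and Apsley showed that this fails for the cone over $\mathbb P^1\times\mathbb P^2$ \cite[Appendix~A]{Aj26}. We show that it fails for every strongly $F$-regular ring which is not $\Q$-Gorenstein.

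\begin{theorem}\label{thm:gap}
Let $R$ be an $F$-finite strongly $F$-regular local ring. Then
\[
 \sup\{s(R,\Delta):\Delta\geq0,\ K_R+\Delta\text{ is $\Q$-Cartier}\}=s(R)
\]
if and only if $R$ is $\Q$-Gorenstein. The supremum does not change if the index is required to be prime to $p$.
\end{theorem}

Section~\ref{sec:background} fixes notation. Section~\ref{sec:det} proves the inequality on which everything else rests. Section~\ref{sec:algebra} bounds the generators of the anticanonical algebra. Section~\ref{sec:complements} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:projective}, and Section~\ref{sec:applications} proves Theorems~\ref{thm:reduction} and~\ref{thm:gap}.

\subsection{Idea of the proof}

Put $q=p^e$. A map $F^e_*R\to R$ is a section of $-(q-1)K_R$. We want to trade sections of this large degree for sections of a fixed degree $N$.

\emph{A determinant.} Multiplication by $f^{1/q}$ on $R^{1/q}$ has a power of $f$ as its determinant. Each splitting destroyed by $f$ puts one row of the matrix into $\fm$. So an element of small order destroys few splittings.

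\emph{Bounded generators.} The anticanonical algebra has many splittings, and all of them are destroyed in degree $\geq q$. Comparing with the determinant, an element of large degree has large order, so it is not a generator. This bounds the degrees of the generators. The same inequality bounds their number.

\emph{Rounding.} Every map is now a combination of monomials in boundedly many generators. We round the exponents down to multiples of $q/N$ and fill the deficit with one anticanonical divisor of bounded order. This leaves boundedly many boundaries, which together carry almost all splittings. Hence one of them carries a positive proportion. No general choice is made, so the residue field may be finite.

\emph{Related work.} Containments of splitting ideals in powers of $\fm$ appear in \cite{MPST19,LP26}, and a Lipschitz bound for $s(R,f^t)$ is in \cite{BST13}. Corollary~\ref{cor:lipschitz} is a version of these whose constant does not depend on the ring. Finite generation of the anticanonical algebra is conjectured in \cite{AP22}, and its $F$-regularity goes back to \cite{Wa94}. We need explicit bounds, so we prove what we use. We claim no priority for finite generation itself, nor for the multiplicity bound in Corollary~\ref{cor:mult}. Theorem~\ref{thm:gap} is a counterpart, for boundaries, of the strict increase of $F$-signature under small morphisms in \cite{MPST19}.

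\subsection{Conventions}

Until Section~\ref{sec:applications}, $(R,\fm,k)$ is an $F$-finite strongly $F$-regular local ring of dimension $d\geq1$, and $s=s(R)$. Such a ring is an excellent normal Cohen--Macaulay domain, and $0<s\leq1$. We write $q=p^e$ and
\[
 \rho=\rho_e=\operatorname{rank}F^e_*R=[k:k^q]\,q^d.
\]
A boundary is an effective $\Q$-divisor. The relation $N(K_R+\Delta)\sim0$ includes that $N\Delta$ is integral.

\section{Background}\label{sec:background}

The facts in this section are standard. See \cite{SS10,BST12} for the first subsection and \cite[Chapters~6, 8--10]{HS06} for the second.

\subsection{Counting splittings}

Put $\cC_e=\Hom_R(F^e_*R,R)$. For $f\in R$ and $\phi\in\cC_e$ we write $f\phi$ for the map $F^e_*z\mapsto\phi(F^e_*(fz))$. Submodules of $\cC_e$ are taken for this action. If $K$ is an effective canonical divisor, Frobenius duality gives
\begin{equation}\label{eq:duality}
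 \cC_e\cong R(-(q-1)K).
\end{equation}
The map $\phi$ attached to $\gamma\neq0$ has divisor $D_\phi=\dv\gamma-(q-1)K$, and it extends to a map $F^e_*R(D_\phi)\to R$.

For a submodule $\cD\subseteq\cC_e$, let $a(\cD)$ be the $k$-dimension of its image in $\cC_e/\Hom_R(F^e_*R,\fm)$, where $k$ acts on the target. By Nakayama's lemma, $a(\cD)$ is the largest $a$ for which $a$ maps in $\cD$ define a surjection $F^e_*R\to R^a$. Clearly
\begin{equation}\label{eq:subadd}
 a(\cD+\cD')\leq a(\cD)+a(\cD').
\end{equation}
For a boundary $\Delta$, a nonzero ideal $\fa$ and $t\geq0$, let $\cC_e(\Delta;\fa^t)$ be the submodule corresponding under \eqref{eq:duality} to
\[
 \fa^{\ceil{t(q-1)}}\,R\bigl(-(q-1)K-\ceil{(q-1)\Delta}\bigr).
\]
The limit $s(R,\Delta;\fa^t)=\lim_ea(\cC_e(\Delta;\fa^t))/\rho_e$ exists, and it is positive exactly when the triple is strongly $F$-regular \cite[Theorems~3.11 and~3.18]{BST12}. We omit $\fa^t$ when $\fa=R$. The splitting ideal $I_e=\{f:a(f\cC_e)=0\}$ satisfies $\ell(R/I_e)/q^d\to s$.

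\subsection{Orders and integral closure}

For a nonzero ideal or element $\fb$ of $R$, put $\ord(\fb)=\min_vv(\fb)/v(\fm)$. Here $v$ runs over the real valuations centered at $\fm$, and the minimum is attained at one of the finitely many Rees valuations of $\fm$. For an integer $n$ we have $f\in\overline{\fm^n}$ if and only if $\ord(f)\geq n$. By a theorem of Rees there is $h$ with $\overline{\fm^{n+h}}\subseteq\fm^n$ for all $n$.

Let $\fb$ be a proper ideal in a Noetherian local ring of characteristic $p$ and dimension at most $D$. There is $h$ such that
\begin{equation}\label{eq:pigeon}
 \fb^{(D+j-1)q+h}\subseteq(\fb^j)^{[q]}\qquad\text{for all $q$ and all }j\geq1.
\end{equation}
Indeed, after a faithfully flat extension of the residue field, $\fb$ has a reduction with $D$ generators, and the pigeonhole principle applies to it.

\section{A determinant inequality}\label{sec:det}

We will apply the next lemma to a ring not yet known to be Noetherian.

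\begin{lemma}\label{lem:det}
Let $A$ be a domain of characteristic $p$ with fraction field $E$, and assume $r=\dim_EF^e_*E<\infty$. Let $M\subseteq F^e_*E$ be a finitely generated $A$-submodule which spans $F^e_*E$ and is stable under multiplication by $F^e_*f$, where $0\neq f\in A$. Let $\pi:M\to A^b$ be a surjection and $\fa$ a finitely generated ideal with $\pi(F^e_*f\cdot M)\subseteq\fa A^b$. Then every valuation $w$ of $E$ which is nonnegative on $A$ satisfies
\[
 q\,b\,w(\fa)\leq r\,w(f).
\]
\end{lemma}

\begin{proof}
Let $V$ be the valuation ring of $w$. The module $VM$ is finitely generated and torsion-free, so it is free of rank $r$. The map $\pi$ extends to a surjection $VM\to V^b$. Choose a basis of $VM$ whose first $b$ members map to the standard basis of $V^b$ and whose other members lie in the kernel. In this basis, the first $b$ rows of the matrix of $F^e_*f$ have entries in $\fa V$. So its determinant $\delta$ satisfies $w(\delta)\geq b\,w(\fa)$. The $q$th power of this operator is the scalar $f$. Hence $\delta^q=f^r$.
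\end{proof}

\begin{corollary}\label{cor:lipschitz}
For every submodule $\cD\subseteq\cC_e$ and every $0\neq f\in R$,
\[
 a(f\cD)\geq a(\cD)-\frac{\rho}{q}\ord(f).
\]
\end{corollary}

\begin{proof}
Put $a=a(\cD)$ and $b=a-a(f\cD)$. Choose $\psi_1,\dots,\psi_a\in\cD$ defining a surjection onto $R^a$. After an invertible linear change over $R$, the maps $f\psi_1,\dots,f\psi_b$ have image in $\fm$. Apply Lemma~\ref{lem:det} with $M=F^e_*R$, $\pi=(\psi_1,\dots,\psi_b)$, $\fa=\fm$ and a valuation computing $\ord(f)$.
\end{proof}

\begin{corollary}\label{cor:mult}
The multiplicity of $R$ is at most $d!\,s^{1-d}$. Its embedding dimension is at most $d!\,s^{1-d}+d-1$.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:lipschitz}, every nonzero $f\in I_e$ has $\ord(f)\geq qa(\cC_e)/\rho=(s+o(1))q$. Comparing the colengths of $I_e$ and of the corresponding power of $\fm$ gives $s\geq e(R)s^d/d!$. The second bound is Abhyankar's inequality for Cohen--Macaulay rings \cite{Ab67}.
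\end{proof}

Next we find a canonical and an anticanonical divisor which are both small. The proof begins with the known fact that $\omega_R$ is a summand of $F^e_*R$, see \cite{Sa15}.

\begin{lemma}\label{lem:small}
There are an effective canonical divisor $K$, an effective Weil divisor $\Gamma$ and $0\neq x\in R$ such that $\dv x=K+\Gamma$ and $\ord(x)\leq d/s$.
\end{lemma}

\begin{proof}
Fix an effective canonical divisor $K_0$. Put $\omega=R(K_0)$ and $\mathfrak t=R(K_0)R(-K_0)$. Thus $\mathfrak t$ contains the image of every map $\omega\to R$.

Let $e\gg0$. By strong $F$-regularity there is $\phi\in\cC_e$ with $\phi(F^e_*1)=1$ and $D_\phi\geq K_0$. So $R\to F^e_*R(D_\phi-K_0)$ splits. Tensoring with $\omega$ and taking reflexive hulls, we see that $\omega$ is isomorphic to a summand $M$ of
\[
 F^e_*R(D_\phi+(q-1)K_0)\cong F^e_*R.
\]
Choose $F^e_*y\in M\setminus\fm M$. Then $y\notin\fm^{[q]}$. By \eqref{eq:pigeon} and the theorem of Rees, $\ord(y)\leq dq+O(1)$.

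Let $\pi:F^e_*R\to R^a$ be a surjection with $a=a(\cC_e)$. For each $z\in R$, the coordinates of $\pi(F^e_*z\cdot-)$ restrict to maps $M\to R$. Hence $\pi(F^e_*y\cdot F^e_*R)\subseteq\mathfrak tR^a$. Lemma~\ref{lem:det} gives
\[
 \ord(\mathfrak t)\leq\frac{\rho}{qa}\ord(y).
\]
Letting $e\to\infty$ we get $\ord(\mathfrak t)\leq d/s$.

The ideal $\mathfrak t$ is generated by products $ug$ with $u\in R(K_0)$ and $g\in R(-K_0)$. One of them, call it $x$, has $\ord(x)=\ord(\mathfrak t)$. Take $K=\dv u+K_0$ and $\Gamma=\dv g-K_0$.
\end{proof}

\section{The anticanonical algebra}\label{sec:algebra}

Fix $K,\Gamma,x$ as in Lemma~\ref{lem:small}. Put
\[
 J_m=R(-mK)\subseteq R,\qquad \cA=\bigoplus_{m\geq0}J_mT^m\subseteq R[T],\qquad \sigma=\frac{s^3}{2d}.
\]
Note that $x\in J_1$. Let $\cA_+$ be the ideal of elements of positive degree.

Maps on $R$ give maps on $\cA$ as follows. Take $\psi\in\cC_e$, extended to $\Frac R$, and $0\leq j<q$. Checking at height one primes, we have $\psi(F^e_*J_{j+qm})\subseteq J_m$. So
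\begin{equation}\label{eq:extend}
 \psi^{(j)}\bigl(F^e_*(fT^{i})\bigr)=
 \begin{cases}\psi(F^e_*f)\,T^m,& i=j+qm,\\ 0,& i\not\equiv j\pmod q\end{cases}
\end{equation}
defines an $\cA$-linear map $F^e_*\cA\to\cA$. It sends elements of degree $\geq q$ into $\cA_+$.

\begin{proposition}\label{prop:generators}
The $R$-algebra $\cA$ is generated by at most
\[
 n_1=(d+1)!\,\sigma^{-d}+d
\]
homogeneous elements, each of degree between $1$ and $n_0=(d+2)/\sigma$.
\end{proposition}

\begin{proof}
\setcounter{claim}{0}
We first record that $\cA$ has many splittings. Then we bound the degrees of the generators, and last their number.

\begin{claim}\label{cl:split}
For every $0\neq c\in\cA$ and all $e\gg0$, some $\cA$-linear map $F^e_*\cA\to\cA$ sends $F^e_*c$ to $1$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:split}]
Let $fT^j$ be a nonzero homogeneous component of $c$. Take $q$ larger than all degrees occurring in $c$, and so large that $\psi(F^e_*f)=1$ for some $\psi\in\cC_e$. Then $\psi^{(j)}$ works.
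\end{proof}

\begin{claim}\label{cl:many}
There are surjections $\pi:F^e_*\cA\to\cA^{b_e}$, with coordinates of the form \eqref{eq:extend}, such that $\liminf b_e/(q\rho)\geq\sigma$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:many}]
For each $0\leq j<q$ choose $a(x^j\cC_e)$ maps $\psi\in\cC_e$ which are jointly surjective on $F^e_*(x^jR)$. As $x^jR\subseteq J_j$, they are jointly surjective on $F^e_*J_j$. Maps $\psi^{(j)}$ with different $j$ are supported in different degrees modulo $q$. So all these maps together define a surjection, with $b_e=\sum_{j<q}a(x^j\cC_e)$. By Corollary~\ref{cor:lipschitz},
\[
 \liminf\frac{b_e}{q\rho}\geq\int_0^1\max\Bigl(0,\,s-\frac ds\,t\Bigr)dt=\frac{s^3}{2d}.\qedhere
\]
\end{proof}

\begin{claim}\label{cl:integral}
Let $0\neq g\in\cA$ be homogeneous of degree $m>n_0$. Then $g$ is integral over $\fa^{d+2}$ for some finitely generated homogeneous ideal $\fa\subseteq\cA_+$.
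\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:integral}]
Put $Q=\ceil{q/m}$. Since $\sigma m>d+2$, we can fix $e$ with $b_e\geq(d+2)\rho Q$. Choose a finitely generated $R$-subalgebra $\cB\subseteq\cA$ which contains $g$, $xT$ and $\pi$-preimages of the standard basis of $\cA^{b_e}$. As $\cB$ is $F$-finite, $M=\cA\cdot F^e_*\cB$ is a finitely generated $\cA$-module. It is stable under $F^e_*g$ and maps onto $\cA^{b_e}$. It spans $F^e_*\Frac\cA$, which has dimension $q\rho$.

The element $g^Q$ has degree at least $q$. So $\pi(F^e_*g^Q\cdot M)$ is a finitely generated submodule of $\cA_+^{\oplus b_e}$. It therefore lies in $\fa\cA^{b_e}$ for an ideal $\fa$ as in the claim. For every valuation $w$ nonnegative on $\cA$, Lemma~\ref{lem:det} gives $b_e\,w(\fa)\leq\rho Q\,w(g)$. Hence $w(g)\geq(d+2)w(\fa)$. Now use the valuative criterion for integral dependence, which holds in any domain.
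\end{proof}

\begin{claim}\label{cl:BS}
In the situation of Claim~\ref{cl:integral}, $g\in\fa^2$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:BS}]
This is the Brian\c con--Skoda argument of \cite[Section~5]{HH90}. Choose a finitely generated graded $R$-subalgebra $\cB\subseteq\cA$ containing $g$, and a homogeneous ideal $\fb\subseteq\cB$ with $\fb\cA=\fa$, such that $g$ is integral over $\fb^{d+2}$. There is $0\neq c\in\cB$ with $cg^q\in\fb^{(d+2)q}$ for all $q$.

We have $\dim\cB\leq d+1$. Containments of homogeneous ideals can be checked at the homogeneous maximal ideal. So \eqref{eq:pigeon} gives $h$ with $\fb^{(d+2)q+h}\subseteq(\fb^2)^{[q]}$ for all $q$. After multiplying $c$ by a nonzero element of $\fb^h$, we have $cg^q\in(\fa^2)^{[q]}$ for all $q$. Applying the map of Claim~\ref{cl:split} gives $g\in\fa^2$.
\end{proof}

By Claim~\ref{cl:BS}, all elements of degree greater than $n_0$ lie in $\cA_+^2$. So $\cA$ is generated in degrees at most $n_0$, and it is Noetherian. Let $\mathfrak n=\fm+\cA_+$. The local ring $\cA_{\mathfrak n}$ is $F$-finite of dimension $d+1$. It is strongly $F$-regular by Claim~\ref{cl:split}, and its $F$-signature is at least $\sigma$ by Claim~\ref{cl:many}. Corollary~\ref{cor:mult} gives $\dim_k\mathfrak n/\mathfrak n^2\leq n_1$. A minimal system of homogeneous algebra generators is a basis of $\cA_+/\mathfrak n\cA_+$, which is a subspace of $\mathfrak n/\mathfrak n^2$.
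\end{proof}

\section{Complements}\label{sec:complements}

We keep the notation of Section~\ref{sec:algebra}.

\subsection{A bounded family of boundaries}

\begin{theorem}\label{thm:family}
For every integer $N\geq1$ there is a set $\Omega$ of at most $N^{n_1}$ boundaries $\Delta$, each with $N(K+\Delta)\sim0$, such that
\[
 \sum_{\Delta\in\Omega}s(R,\Delta;\fa^t)\ \geq\ s(R;\fa^t)-\frac{d\,(n_0n_1+1)}{sN}
\]
for every nonzero ideal $\fa$ and every $t\geq0$.
\end{theorem}

\begin{proof}
Let $g_iT^{l_i}$, $1\leq i\leq n$, be generators of $\cA$ as in Proposition~\ref{prop:generators}. The divisors $\Gamma_i=\dv g_i-l_iK$ are effective, and $\Gamma_i\sim-l_iK$. Let $\Omega$ consist of the divisors
\[
 \Delta_m=\frac1N\Bigl(m_0\Gamma+\sum_{i=1}^nm_i\Gamma_i\Bigr),
\]
where the $m_i$ are nonnegative integers with $m_0\geq1$ and $m_0+\sum_{i\geq1}m_il_i=N$. Each of $m_1,\dots,m_n$ is less than $N$, so $|\Omega|\leq N^{n_1}$. Also
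\[
 N(K+\Delta_m)=\dv\Bigl(x^{m_0}\prod_{i\geq1}g_i^{m_i}\Bigr).
\]

Let $q\geq N$. Put $\eta=(n_0n_1+1)/N$ and $y=x^{\ceil{\eta q}}$. The ideal $J_{q-1}$ is generated by the monomials $g^\alpha$ with $\sum_i\alpha_il_i=q-1$. For such an $\alpha$, put
\[
 m_i=\lfloor N\alpha_i/q\rfloor\quad(i\geq1),\qquad m_0=N-\sum_{i\geq1}m_il_i.
\]
The sum $\sum_{i\geq1}m_il_i$ lies between $N(q-1)/q-n_0n_1$ and $N(q-1)/q$. So $1\leq m_0\leq n_0n_1+1$, and $\Delta_m\in\Omega$. Since $\Gamma\leq\dv x$,
\[
 \dv(yg^\alpha)-(q-1)K=\dv y+\sum_i\alpha_i\Gamma_i\geq(q-1)\Delta_m.
\]
The left side is integral, so it is at least $\ceil{(q-1)\Delta_m}$. In view of \eqref{eq:duality}, this proves
\[
 y\,\cC_e(0;\fa^t)\subseteq\sum_{\Delta\in\Omega}\cC_e(\Delta;\fa^t).
\]
By \eqref{eq:subadd} and Corollary~\ref{cor:lipschitz},
\[
 \sum_{\Delta\in\Omega}a\bigl(\cC_e(\Delta;\fa^t)\bigr)\geq a\bigl(\cC_e(0;\fa^t)\bigr)-\rho\,\frac{\ceil{\eta q}}q\cdot\frac ds.
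\]
Divide by $\rho$ and let $e\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\sigma=s^3/(2d)$ and $s\leq1$, there is $C_d$ such that
\[
 2d\,(n_0n_1+1)\,s^{-2}\leq C_d\,s^{-(3d+5)}.
\]
For $N$ as in the theorem, apply Theorem~\ref{thm:family} with $\fa=R$. It gives $\sum_{\Delta\in\Omega}s(R,\Delta)\geq s/2$. So some $\Delta\in\Omega$ has $s(R,\Delta)\geq s/(2N^{n_1})>0$. For this $\Delta$ the pair $(R,\Delta)$ is strongly $F$-regular.
\end{proof}

\subsection{The projective case}

\begin{proof}[Proof of Corollary~\ref{cor:projective}]
Let $R$ be the local ring at the vertex of $S=\bigoplus_mH^0(X,mL)$. It has dimension $d+1$. We can make all choices above homogeneous. In Lemma~\ref{lem:small}, take $K_0$ homogeneous. Then $\mathfrak t$ is generated by products of homogeneous elements, so $x$, $K$ and $\Gamma$ can be taken homogeneous. The ideals $J_m$ are then homogeneous, so the $g_i$ can be taken homogeneous too.

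Thus the boundary of Theorem~\ref{thm:main} is the cone over a boundary $\Delta$ on $X$. The formula for $N(K+\Delta_m)$ shows that $-N(K_X+\Delta)\sim aL$ for some integer $a$. The pair $(X,\Delta)$ is globally $F$-regular by \cite[Proposition~5.3]{SS10}. So $-(K_X+\Delta)$ is big by \cite[Theorem~4.3]{SS10}, and $a>0$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Reduction modulo $p$}

We use the following theorem of Ma and Schwede \cite[Section~7]{MS21}. Let $\mathcal X$ be a normal scheme, flat and projective over the local ring at a prime $\fp\mid p$ of a ring of algebraic integers, with normal closed fiber. Let $\mathcal D$ be a horizontal boundary such that $K_{\mathcal X}+\mathcal D$ is $\Q$-Cartier of index prime to $p$. If the closed fiber of $(\mathcal X,\mathcal D)$ is strongly $F$-regular, then the generic fiber is klt.

So it is enough to lift one boundary from one prime. A boundary of index $N$ is a solution of a linear system of size polynomial in $N$. Such a solution lifts unless $\fp$ divides a certain minor.

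\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
\setcounter{claim}{0}
Let $E$ be the number field. We may assume that infinitely many $S_\fp$ are strongly $F$-regular, as otherwise there is nothing to prove. Then $S$ is Cohen--Macaulay. So it is a graded free module over a polynomial subring $E[z_0,\dots,z_d]$ generated by linear forms.

Choose an effective Weil divisor $K'\sim K_X+bL$ on $X$, with $b>0$. Choose a nonzero homogeneous $f\in S$ with $\dv f=K'+D$ and $D\geq0$. Then choose a nonzero homogeneous $u\in S$ with $\dv u=D+D'$, where $D'\geq0$ has no component in common with $K'$. Thus $K'$ is the positive part of $\dv f-\dv u$. For homogeneous $h\neq0$ and all $N$, we get
\begin{equation}\label{eq:colon}
 \dv h\geq NK'\quad\Longleftrightarrow\quad u^Nh\in f^NS.
\end{equation}

Spread everything out over $\Lambda=\cO_E[1/M]$. For suitable $M$, the following hold. The ring $S_\Lambda$ is graded free over $\Lambda[z_0,\dots,z_d]$. The scheme $\mathcal X=\Proj S_\Lambda$ is normal, with normal integral fibers $X_\fp$ whose section rings are the $S_\fp$. The linear equivalence $K'\sim K_X+bL$ and the formulas for $\dv f$ and $\dv u$ hold on $\mathcal X$ and on each fiber, where $K'$ and $D'$ still have no common component. Hence \eqref{eq:colon} holds on $\mathcal X$ and on each fiber, for all $N$. After scaling $f$ and $u$ and enlarging $M$, the matrices of multiplication by $f$ and $u$ have entries in $\cO_E[z_0,\dots,z_d]$.

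For $0\leq m\leq bN$, consider the map of free $\Lambda$-modules
\[
 \Phi_{N,m}:(S_\Lambda)_m\oplus(S_\Lambda)_{m+N\deg u-N\deg f}\longrightarrow(S_\Lambda)_{m+N\deg u},
 \qquad(h,g)\longmapsto u^Nh-f^Ng.
\]
Call $\fp$ \emph{$N$-special} if the rank of one of these maps drops modulo $\fp$.

\begin{claim}\label{cl:count}
The $N$-special primes lie over $O(N^{d+2})$ rational primes.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:count}]
In the monomial bases, $\Phi_{N,m}$ has $O(N^d)$ rows. Its entries are, up to sign, coefficients of entries of the $N$th powers of two fixed polynomial matrices. So they are algebraic integers of absolute value at most $\exp(O(N))$ in every complex embedding. Choose a nonzero minor of largest size. By Hadamard's inequality its norm is at most $\exp(O(N^{d+1}))$, so it has $O(N^{d+1})$ prime factors. The rank can drop only at primes dividing this minor. There are $O(N)$ values of $m$.
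\end{proof}

\begin{claim}\label{cl:lift}
Suppose that $\fp\mid p$ is not $N$-special, that $p\nmid N$, and that $s(S_\fp)>0$ and $N\geq C_{d+1}s(S_\fp)^{-(3d+8)}$. Then $X$ is of Fano type.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:lift}]
Corollary~\ref{cor:projective} gives a strongly $F$-regular pair $(X_\fp,\Delta)$ with $-N(K_{X_\fp}+\Delta)\sim aL$ and $a>0$. So $N(K'+\Delta)=\dv h$ for some $h\in S_\fp$ of degree $m=bN-a$. By \eqref{eq:colon}, $h$ is the first entry of a vector in the kernel of $\Phi_{N,m}$ modulo $\fp$. As the rank does not drop, this vector lifts to the kernel over the local ring $\Lambda_\fp$. Let $\tilde h$ be the lift of $h$.

By \eqref{eq:colon} again, $\mathcal D=\frac1N\dv\tilde h-K'$ is a horizontal boundary on $\mathcal X_{\Lambda_\fp}$. It restricts to $\Delta$, and $-N(K_{\mathcal X}+\mathcal D)\sim aL$. By the theorem of Ma and Schwede its generic fiber is klt. So it is a log Fano boundary on $X$.
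\end{proof}

Now assume that $X$ is not of Fano type. Given $B$, use Bertrand's postulate to choose a prime number $N\geq C_{d+1}B^{c(3d+8)}$ with $N=O(B^{c(3d+8)})$. Suppose that $p\leq B$, $\fp\mid p$ and $s(S_\fp)\geq p^{-c}$. By Claim~\ref{cl:lift}, either $p\mid MN$ or $\fp$ is $N$-special. By Claim~\ref{cl:count}, the number of such $p$ is
\[
 O\bigl(B^{c(3d+8)(d+2)}\bigr)=O(\sqrt B).\qedhere
\]
\end{proof}

\subsection{The $F$-signature gap}

We return to the notation of Section~\ref{sec:algebra}. The maps allowed by a boundary of index prime to $p$ form a cyclic module. The next lemma says that the modules $J_m$ are far from cyclic unless $R$ is $\Q$-Gorenstein.

\begin{lemma}\label{lem:noncyclic}
Assume that $R$ is not $\Q$-Gorenstein. There are an integer $l>0$, a discrete valuation $v$ centered at $\fm$ with integer values, and constants $\lambda,\kappa>0$ with the following property. Put $W_m=\{\gamma\in J_{lm}:v(\gamma)\geq\lambda m\}$. For all $m\gg0$ and all $h\in J_{lm}$,
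\[
 \ell\bigl(J_{lm}/(hR+W_m)\bigr)\geq\kappa m^d.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:generators} there is $l$ such that $I=J_l$ satisfies $J_{lm}=I^m$ for all $m$. The ideal $I$ is not principal. So its blowup is not finite over the normal scheme $\Spec R$, and the closed fiber has a component $Z$ of positive dimension.

Let $v$ be a Rees valuation of the local ring of the blowup at the generic point of $Z$. By the dimension formula, the residue field of $v$ has transcendence degree $d-1$ over $k$. Since $\dim Z>0$, there are $g_1,g_2\in I$ with $v(g_1)=v(g_2)=v(I)$ such that the residue of $g_2/g_1$ is transcendental over $k$.

The graded ring of $v$ on $\Frac R$ has transcendence degree $d$ over $k$. Its fraction field is generated over $k$ by initial forms of elements of $\fm$. So we can choose $f_1,\dots,f_{d-1}\in\fm$ such that the initial forms of $g_2/g_1,f_1,\dots,f_{d-1}$ are algebraically independent over $k$. Put $\mu=\max_iv(f_i)$.

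Let $\delta>0$ and $\lambda=v(I)+\delta$. The elements
\[
 g_1^{m-i}g_2^if^\alpha,\qquad0\leq i\leq m,\quad|\alpha|<\delta m/\mu,
\]
lie in $I^m$, have value less than $\lambda m$, and have linearly independent initial forms. Hence
\[
 \ell(I^m/W_m)\geq\frac{\delta^{d-1}m^d}{\mu^{d-1}(d-1)!}.
\]
On the other hand, $I^m/W_m$ is killed by $\fm^{\ceil{\delta m}}$. So a cyclic submodule has length at most $C(\delta m+1)^d$, where $C$ depends only on $R$. For small $\delta$, the coefficient of $m^d$ in the first bound is larger than the one in the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We first compare the two suprema. Let $K+\Delta$ be $\Q$-Cartier, and put
\[
 \Delta_r=\frac{p^r\Delta+\Gamma}{p^r+1}.
\]
Then $(p^r+1)(K+\Delta_r)=p^r(K+\Delta)+\dv x$. So $K+\Delta_r$ has index prime to $p$ for $r\gg0$. As $\Delta_r\leq\Delta+\dv x/(p^r+1)$, Corollary~\ref{cor:lipschitz} gives
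\[
 s(R,\Delta_r)\geq s(R,\Delta)-\frac{d}{s(p^r+1)}.
\]
So the two suprema agree. If $R$ is $\Q$-Gorenstein, then $\Delta=0$ shows that they equal $s$.

Assume now that $R$ is not $\Q$-Gorenstein. Take $l,v,\lambda,\kappa$ from Lemma~\ref{lem:noncyclic}, and put
\[
 \theta=\min\Bigl(\frac s{4\lambda},\frac1{2l}\Bigr).
\]
Let $\Delta$ be a boundary with $n(K+\Delta)=\dv h$, where $p\nmid n$. Assume $s(R,\Delta)\geq s/2$. We show that $s-s(R,\Delta)\geq\kappa\theta^d$. This finishes the proof, because $\kappa$ and $\theta$ do not depend on $\Delta$.

Take $q\equiv1\pmod n$ large, and let $m$ be the largest multiple of $n$ with $m\leq\theta q$. Identify $\cC_e$ with $J_{q-1}$. Then $\cC_e(\Delta)$ is generated by $\phi=h^{(q-1)/n}$. Let $V=\cC_e/\Hom_R(F^e_*R,\fm)$, viewed as an $R$-module through the source action, and let $\bar\phi\in V$ be the class of $\phi$. By the definition of the $F$-signature,
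\begin{equation}\label{eq:difference}
 s-s(R,\Delta)=\lim\frac{\ell(V/R\bar\phi)}{q^d}.
\end{equation}
Consider the $R$-linear map
\[
 \beta:J_{lm}\longrightarrow V,\qquad\gamma\longmapsto h^{(q-1-lm)/n}\gamma.
\]
It sends $h^{lm/n}$ to $\bar\phi$.

We claim that $\ker\beta\subseteq W_m$. If $\gamma\in J_{lm}\setminus W_m$, then $\ord(\gamma)\leq v(\gamma)<\lambda m\leq sq/4$. By Corollary~\ref{cor:lipschitz} and $s(R,\Delta)\geq s/2$, we have $a(\gamma\,\cC_e(\Delta))>0$ once $q$ is large, independently of $\gamma$. This says that $\gamma\bar\phi\neq0$. Since $\gamma\bar\phi=h^{lm/n}\beta(\gamma)$, we get $\beta(\gamma)\neq0$, as claimed.

Therefore
\[
 \ell(V/R\bar\phi)\geq\ell\bigl(J_{lm}/(h^{lm/n}R+\ker\beta)\bigr)
 \geq\ell\bigl(J_{lm}/(h^{lm/n}R+W_m)\bigr)\geq\kappa m^d.
\]
As $m/q\to\theta$, the required inequality follows from \eqref{eq:difference}.
\end{proof}

\end{document}
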